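\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ss}{\mathbb S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\se}{\mathsf e}
\newcommand{\loc}{\textup{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title{Constraint maps: singularities vs flat points of the obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Figalli, Guerra, Kim and Shahgholian proved that minimizing constraint maps are $C^{1,1}$ near their free boundaries when the obstacle is uniformly convex, and that this can fail when the obstacle has a flat side. We locate the threshold between these two behaviors.

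First, in all dimensions, regularity holds if the caps of height $t$ of the obstacle have diameter $O(|\log t|^{-N})$ for every $N$. This covers every real-analytic convex obstacle, and no single $N$ is enough.

Second, for maps from $\R^3$ to $\R^3$ the threshold is a Dini condition. For instance, a flat point with profile $\exp(-s^{-\alpha})$ preserves regularity exactly when $\alpha<1$, so strict convexity does not suffice. The proof rests on an extension of the degree-one theorem of Brezis, Coron and Lieb to arbitrary metrics on the two-sphere.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K\subset\R^m$ be a compact convex set with smooth boundary and non-empty interior, let $M:=\R^m\setminus K$, and let $\Omega\subset\R^n$ be a bounded domain, with $n,m\geq2$. A map $u\in W^{1,2}(\Omega;\overline M)$ is a \emph{minimizing constraint map} if it has the least Dirichlet energy $\int_\Omega|Du|^2\,dx$ among the maps in $W^{1,2}(\Omega;\overline M)$ with the same boundary values. The set $K$ is the \emph{obstacle}.

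Such a map carries two distinguished sets: the \emph{free boundary} $\Omega\cap\partial u^{-1}(M)$, and the set $\Sigma(u)$ of its discontinuities. Figalli, Guerra, Kim and Shahgholian \cite{FGKS} showed that these sets are disjoint if $K$ is uniformly convex, and that they can meet if $\partial K$ contains a piece of a hyperplane. Neither result applies to an obstacle whose curvature vanishes at a single point. This paper is devoted to the following question:
\begin{center}
\textit{How flat can the obstacle be before discontinuities reach the free boundary?}
\end{center}
It is convenient to name the two possible outcomes.

\begin{defn}
The obstacle $K$ is \emph{$n$-regular} if for every $\Lambda>0$ there are $\delta\in(0,\frac12)$ and $c>1$ such that every minimizing constraint map $u$ on $B_2\subset\R^n$ with $\|u\|_{W^{1,2}(B_2)}\leq\Lambda$ satisfies
\begin{equation}\label{eq:reg}
\|u\|_{C^{1,1}(B_1\cap B_\delta(u^{-1}(M)))}\leq c.
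\end{equation}
It is \emph{$n$-singular} if some minimizing constraint map on a ball of $\R^n$ is discontinuous at a point of its free boundary.
\end{defn}

\subsection{A brief overview of the literature}

The partial regularity theory of constraint maps is due to Duzaar \cite{D}, Duzaar--Fuchs \cite{DF} and Luckhaus \cite{L}. The optimal $C^{1,1}$ regularity away from $\Sigma(u)$ was proved in \cite{FKS}, and Liu \cite{Liu} recently extended it to obstacles of class $C^{1,1}$.

The work closest to ours is \cite{FGKS}. In the terminology above, its Theorem 1.1 says that uniformly convex obstacles are $n$-regular, and its Theorem 1.4 implies that obstacles with a flat side are $n$-singular when $n=m\geq3$. The unique continuation estimate behind the first result was strengthened in \cite{FGKS2}. That paper also proves the minimality of the radial solution for $n\geq7$; the remaining dimensions were settled in \cite{DLLM}. We know of no earlier result on the question above between uniform convexity and flat sides.

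\subsection{Main results}

For $p\in\partial K$ let $\nu(p)$ be the unit normal pointing into $M$, and set
\[
\ell_p(y):=\nu(p)\cdot(y-p),\qquad C_p(t):=\{q\in\partial K:\ell_p(q)\geq-t\}.
\]
Let $S_p(t)$ be the orthogonal projection of the \emph{cap} $C_p(t)$ onto the tangent plane $\{\ell_p=0\}$. It is also the projection of $K\cap\{\ell_p\geq-t\}$, so it is convex. We measure its size in three ways:
\begin{itemize}
\item $s_p(t)$ is the radius of the largest ball in $S_p(t)$ centered at $p$;
\item $r_p(t)$ is the radius of the largest ball in $S_p(t)$;
\item $\omega(t):=\sup_p\diam S_p(t)$.
\end{itemize}
Uniform convexity means $\omega(t)=O(\sqrt t)$, and strict convexity means $\omega(0^+)=0$. Our first result replaces $\sqrt t$ by a logarithmic rate.

\begin{thm}\label{thm:all}
Suppose that
\begin{equation}\label{eq:log}
\omega(t)=O(|\log t|^{-N})\quad\text{as }t\to0,\qquad\text{for every }N>0.
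\end{equation}
Then $K$ is $n$-regular for every $n$. For given $n$ and $\Lambda$, the estimate \eqref{eq:reg} requires \eqref{eq:log} only for one exponent $N=N(n,K,\Lambda)$.
\end{thm}

\begin{rem}
Suppose that $K$ has finite type, that is, every line has finite order of contact with $\partial K$. By compactness these orders are bounded by some $k$, and Taylor's formula gives $\omega(t)=O(t^{1/k})$. So Theorem \ref{thm:all} covers these obstacles, and in particular \emph{all real-analytic convex obstacles}. It also allows points of infinite flatness.
\end{rem}

In the first dimension where discontinuities occur, we can allow much more and prove a converse.

\begin{thm}\label{thm:3d}
Let $K\subset\R^3$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\displaystyle\sup_{p\in\partial K}\int_0^1r_p(t)\,\frac{dt}t<\infty$, then $K$ is $3$-regular.
\item If $\displaystyle\sup_{p\in\partial K}\int_0^1s_p(t)\,\frac{dt}t=\infty$, then $K$ is $n$-singular for every $n\geq3$.
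\end{enumerate}
\end{thm}

The two integrals differ only in whether the inscribed discs are centered. Part (i) applies whenever $\partial K$ has positive mean curvature (see \eqref{eq:mean}), and thus to some obstacles with cylindrical parts. Part (ii) applies to some strictly convex obstacles. So strict convexity is neither necessary nor sufficient for $3$-regularity.

Both parts need to know that tangent maps have no branch points. For the round sphere this is a theorem of Brezis, Coron and Lieb \cite[Theorem 7.4]{BCL}. Here $\partial K$ is far from round, so we prove the following extension, which we have not found in the literature.

\begin{thm}\label{thm:deg}
Let $\mathcal N$ be the two-sphere with an arbitrary smooth Riemannian metric, and let $f\colon\Ss^2\to\mathcal N$ be smooth and non-constant. If $f(x/|x|)$ is an energy minimizing map from $B_1\subset\R^3$ to $\mathcal N$, then $f$ is a conformal diffeomorphism.
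\end{thm}

In high dimensions branching does occur, and it makes \eqref{eq:log} sharp. Call a smooth convex body $K_2\subset\R^2$ a \emph{profile} if it is symmetric in both coordinate axes, and let
\[
K_m:=\{(y',y_m)\in\R^{m-1}\times\R:(|y'|,y_m)\in K_2\}.
\]
Near a pole of a body of revolution, we write $\psi(s)$ for the depth of the boundary below the tangent plane at distance $s$ from the axis.

\begin{thm}\label{thm:high}
Let $K_2$ be a profile such that $\int_0s^{\gamma-1}\log(1/\psi(s))\,ds=\infty$ for some $\gamma>0$. Then for every large $n$ there is $m$ such that $K_m$ is $n$-singular.
\end{thm}

For bodies of revolution these theorems give exact criteria.

\begin{cor}\label{cor:rev}
\begin{enumerate}[label=\textup{(\roman*)}]
\item A smooth convex body of revolution in $\R^3$ is $3$-regular if
\[
\int_0\log\frac1{\psi(s)}\,ds<\infty
\]
at both poles, and it is $3$-singular otherwise.
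\item Let $K_2$ be a profile with positive curvature away from the poles and with $\psi''$ non-decreasing for small $s>0$. Then $K_m$ is $n$-regular for all $n$ and $m$ if and only if, for every $\e>0$, we have $\psi(s)\geq\exp(-s^{-\e})$ for all small $s$.
\end{enumerate}
\end{cor}

For example, take a profile as in (ii) with $\psi(s)=\exp(-s^{-\alpha})$. Then $K_m$ is strictly convex and $\omega(t)=O(|\log t|^{-1/\alpha})$, by \eqref{eq:width}. The body $K_3$ is $3$-regular exactly when $\alpha<1$. On the other hand, for every $\alpha>0$ some $K_m$ is $n$-singular for some $n$. Hence no single $N$ can be used in \eqref{eq:log}.

\begin{rem}
We do not close the gap between $r_p$ and $s_p$ for general obstacles in $\R^3$, and we do not determine the exact threshold for a fixed pair $(n,m)\neq(3,3)$ with $n,m\geq3$. Also, our negative results each produce one minimizer, whereas \cite[Theorem 1.4]{FGKS} applies to all minimizers with suitable boundary data.
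\end{rem}

Let us describe the strategy. The proof in \cite{FGKS} bounds from below the Laplacian of the distance $w$ from $u$ to $K$, and this is where uniform convexity enters. We use instead the affine functions $\ell_p(u)$. They are harmonic wherever they are positive, and there $u$ is trapped above a small cap. If the preimages of caps are thin, then $w$ must double within a short distance. If these distances are summable, $w$ cannot be both small and positive. This chain of doubling points is modeled on Domar's argument \cite{Do} for subharmonic functions.

Conversely, $\ell_p(u)$ is superharmonic and almost non-negative near the fiber over $p$. If the same series diverges, a Harnack chain carries its positivity along the fiber up to a discontinuity. The resulting dichotomy is analogous to the one between dead cores and the strong maximum principle in V\'azquez's theorem \cite{V}.

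\subsection{Organization of the paper}

Section \ref{sec:prelim} recalls known facts and proves the two propagation lemmas. Theorems \ref{thm:all}, \ref{thm:deg}, \ref{thm:3d} and \ref{thm:high} are proved in Sections \ref{sec:all}, \ref{sec:deg}, \ref{sec:3d} and \ref{sec:high}, in this order. Section \ref{sec:rev} contains the proof of Corollary \ref{cor:rev}.

\subsection{Notation}

We write $\rho$ for the signed distance to $\partial K$, positive in $M$, and $\Pi$ for the nearest point projection onto $\partial K$. Both are smooth in a neighborhood of $\overline M$, where we set $\nu:=\nabla\rho=\nu\circ\Pi$. We fix $R_0>0$ such that $B_{R_0}(p-R_0\nu(p))\subset K$ for all $p\in\partial K$. For a map $u$ we put
\[
w:=\rho\circ u,\qquad E(u,x,r):=r^{2-n}\int_{B_r(x)}|Du|^2 .
\]
Note that $\ell_p(u)\leq w$ for every $p\in\partial K$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Known results for minimizing constraint maps}

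Let $u$ be a minimizing constraint map. We use the following facts, whose original sources are \cite{D,DF,L,FKS,FGKS}. The numbers in brackets refer to the statements in \cite{FGKS}.

\begin{enumerate}[label=\textup{(K\arabic*)}]
\item\label{EL} [(1.2)] Weakly, $-\Delta u=\mu\,\nu(u)$, where $\mu=\Hess\rho_u(Du,Du)\chi_{\{w=0\}}\geq0$.
\item\label{mon} [Lemma 2.1] The function $r\mapsto E(u,x,r)$ is non-decreasing. If it is constant, then $u$ is $0$-homogeneous about $x$.
\item\label{cpt} [Lemma 2.2] A sequence of minimizers that is bounded in $W^{1,2}$ subconverges in $W^{1,2}_\loc$ to a map that minimizes in compact subsets.
\item\label{eps} [Theorems 2.4, 2.6, Corollary 2.5] There is $\e_0=\e_0(n,K)>0$ such that $E(u,x,2r)\leq\e_0^2$ implies $r|Du|+r^2|D^2u|\leq C$ in $B_r(x)$. The set $\Sigma(u)=\{x:E(u,x,0^+)\geq\e_0^2\}$ is closed and has dimension at most $n-3$, and $u$ is $C^{1,1}_\loc$ outside it. Consequently, the convergence in \ref{cpt} is locally $C^1$ away from the discontinuities of the limit.
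\item\label{dist} [Corollaries 3.3, 3.8] The function $w$ is continuous and subharmonic. On compact subsets, its modulus of continuity and $\sup|u|$ are controlled by $n$, $K$ and $\|u\|_{W^{1,2}}$. In particular $u^{-1}(M)=\{w>0\}$ is open, and $u$ is harmonic there.
\item\label{ucp} [Theorem 1.2] If $\|u\|_{W^{1,2}(B_4)}\leq\Lambda$ and $E(u,0,1)\geq\e_0^2$, then $\int_{B_1}|Du|^{-\gamma}\leq C$, where $\gamma,C>0$ depend only on $n$, $K$ and $\Lambda$.
\item\label{bdry} [Remark 6.1; see \cite{DF}] If $\Omega=B_1$ and $u|_{\partial B_1}$ is smooth, then $u$ is $C^{1,1/2}$ in a closed collar of $\partial B_1$. The width of the collar and the norm are uniform when the boundary values stay bounded in $C^2$.
\end{enumerate}

\subsection{Geometry of caps}

\begin{lem}\label{lem:caps}
Let $p,q\in\partial K$ and $t>0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $y\in\overline M$, $\ell_p(y)\geq0$ and $\rho(y)\leq t$, then $\Pi(y)\in C_p(t)$.
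\item If $q\in C_p(t)$, then $|\nu(q)-\nu(p)|^2\leq2t/R_0$.
\item $C_q(t)\subset C_p(t+|\nu(q)-\nu(p)|\diam K)$.
\item If $t\leq R_0/2$, then $\nu\cdot\nu(p)\geq\frac12$ on $C_p(t)$, and $C_p(t)$ is a graph over $S_p(t)$.
\item There is $c_K>0$ such that $|q-p|\leq\min\{c_K,s_p(t)\}$ implies $q\in C_p(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $|y-\Pi(y)|\leq t$. For (b), the point $q-R_0\nu(q)+R_0\nu(p)$ lies in $K$, so $\ell_p(q)+R_0(1-\nu(q)\cdot\nu(p))\leq0$. For (c), use $\ell_p(y)=\min_{z\in K}\nu(p)\cdot(y-z)$. Finally, a boundary point where $\nu\cdot\nu(p)>0$ is the highest point of $K$ on its line parallel to $\nu(p)$. This gives (e), and together with (b) it gives (d).
\end{proof}

\subsection{Two propagation lemmas}

The first lemma forces $w$ to grow.

\begin{lem}\label{lem:grow}
Let $u$ be a minimizing constraint map in $\Omega\supset B_\sigma(x)$. Suppose that $t:=w(x)>0$, let $p:=\Pi(u(x))$, and assume that
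\begin{equation}\label{eq:thin}
\big|B_\sigma(x)\cap\{0<w<2t\}\cap\{\Pi\circ u\in C_p(2t)\}\big|<\tfrac12|B_\sigma|.
\end{equation}
Then there is $x'\in B_\sigma(x)$ with $w(x')=2t$ and $\Pi(u(x'))\in C_p(2t)$.
\end{lem}

\begin{proof}
Let $h:=\ell_p(u)$, so that $h\leq w$ and $h(x)=t$. Let $V$ be the component of the open set $B_\sigma(x)\cap\{0<w<2t,\ h>0\}$ that contains $x$. By Lemma \ref{lem:caps}(a), $V$ is contained in the set in \eqref{eq:thin}.

If $w=2t$ at some point of $\partial V\cap B_\sigma(x)$, then $h\geq0$ there, and that point is the required $x'$. Otherwise $h$ tends to zero on $\partial V\cap B_\sigma(x)$. Since $h$ is harmonic in $V$, the function $h\chi_V$ is then subharmonic in $B_\sigma(x)$. The mean value inequality gives $t\leq2t|V|/|B_\sigma|<t$, a contradiction.
\end{proof}

The second lemma prevents a superharmonic function from decaying too fast.

\begin{lem}\label{lem:chain}
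Let $\theta:=2^{-n-1}$ and $t_0>0$. Consider radii $\sigma_0\geq\sigma_1\geq\dots>0$ and points $x_j$ with $|x_{j+1}-x_j|\leq\sigma_j$. Suppose that, in each ball $B_{3\sigma_j}(x_j)$, the function $v$ is continuous, superharmonic and satisfies $v\geq-\theta^{j+1}t_0$. If $v\geq t_0$ in $B_{\sigma_0}(x_0)$, then $v(x_j)\geq\theta^jt_0$ for all $j$.
\end{lem}

\begin{proof}
Let $m_j\leq v(x_j)$ be the average of $v$ over $B_{\sigma_j}(x_j)$. Assume inductively that $m_j\geq\theta^jt_0$, and put $\tau:=\theta^{j+1}t_0$. We have $B_{\sigma_j}(x_j)\subset B_{2\sigma_j}(x_{j+1})\subset B_{3\sigma_j}(x_j)$, and $v+\tau$ is non-negative and superharmonic in the last ball. Hence
\[
m_{j+1}+\tau\geq\fint_{B_{2\sigma_j}(x_{j+1})}(v+\tau)\geq2^{-n}(m_j+\tau)\geq2\tau .\qedhere
\]
\end{proof}

\section{Regularity near free boundaries}\label{sec:all}

We first turn \ref{ucp} into a bound on the preimages of small balls.

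\begin{lem}\label{lem:meas}
Let $u$ be as in \ref{ucp}, and let $\beta:=\gamma/(2+\gamma)$. Then
\[
|B_1\cap\{|u-p|<s\}|\leq Cs^\beta\qquad\text{for all }p\in\R^m,\ s>0,
\]
where $C=C(n,K,\Lambda)$.
\end{lem}

\begin{proof}
The function $G(y):=\sqrt{s^2+|y-p|^2}$ is convex, with $|\nabla G|\leq1$ everywhere and $\Hess G\geq\frac1{3s}\mathrm{Id}$ in $B_s(p)$. Test \ref{EL} with $\zeta\,\nabla G(u)$, where $\zeta\in C_c^\infty(B_2)$ is non-negative and equals $1$ in $B_1$. Writing $X:=B_1\cap\{|u-p|<s\}$, we obtain
\[
\frac1{3s}\int_X|Du|^2\leq C\int_{B_2}\big(|Du|+|Du|^2\big)\leq C .
\]
Splitting $X$ according to whether $|Du|>\tau$ and using \ref{ucp}, we get $|X|\leq Cs\tau^{-2}+C\tau^\gamma$. Now take $\tau=s^{1/(2+\gamma)}$.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $u$ be as in \ref{ucp}, and assume \eqref{eq:log} for $N=2n/\beta$. There is $\eta=\eta(n,K,\Lambda)>0$ such that $w\leq\eta$ in $B_1$ implies $w(0)=0$.
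\end{lem}

\begin{proof}
On the set in \eqref{eq:thin} we have $|u-p|\leq\omega(2t)+4t$. By Lemma \ref{lem:meas} and \eqref{eq:log}, for small $t$ the hypothesis \eqref{eq:thin} therefore holds with $\sigma=\sigma(t):=C|\log t|^{-2}$, provided that $B_\sigma(x)\subset B_1$.

Suppose that $t_0:=w(0)>0$, and let $t_j:=2^jt_0$. For small $\eta$,
\[
\sum_{j:\,t_j\leq\eta}\sigma(t_j)\leq\frac C{|\log\eta|}<\frac12 .
\]
Starting from $x_0=0$, Lemma \ref{lem:grow} thus produces points $x_j\in B_{1/2}$ with $w(x_j)=t_j$, up to and including the first $j$ with $t_j>\eta$. This contradicts $w\leq\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\|u\|_{W^{1,2}(B_2)}\leq\Lambda$, and let $x_0\in B_{3/2}$ satisfy $w(x_0)>0$. It suffices to bound $u$ in $C^{1,1}$ on a ball of uniform radius around $x_0$.

By \ref{mon} and \ref{dist}, the maps $u(x_0+r\,\cdot)$ with $r\leq\frac1{16}$ are bounded in $W^{1,2}(B_4)$ by a constant $\Lambda'=\Lambda'(n,K,\Lambda)$. Take $\eta$ from Lemma \ref{lem:vanish} for this $\Lambda'$. By \ref{dist}, there is a uniform $r\leq\frac1{16}$ such that $w$ oscillates by at most $\eta/2$ in $B_r(x_0)$.

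If $w(x_0)>\eta/2$, then $u$ is harmonic and bounded in $B_r(x_0)$, and we are done. Otherwise $w\leq\eta$ in $B_r(x_0)$. Since $w(x_0)>0$, Lemma \ref{lem:vanish} forces $E(u,x_0,r)<\e_0^2$, and \ref{eps} concludes the proof.
\end{proof}

\section{Tangent maps into a two-sphere}\label{sec:deg}

In this section we prove Theorem \ref{thm:deg}. As in \cite{BCL}, we show that a singularity of higher degree can be split at a profit. Our competitor is built from the classical polar derivative of a polynomial (see \cite{Ma}), and we average over the direction of the splitting. A competitor with two centers also appears in the recent study \cite{GGZ} of tangent maps into complex projective spaces.

The map $f$ is harmonic. Its Hopf differential vanishes because the domain is a sphere, so $f$ is weakly conformal. We identify $\Ss^2$, oriented by the outer normal, and $\mathcal N$ conformally with $\mathbb{CP}^1$, choosing the orientation of $\mathcal N$ so that $f$ is holomorphic. Then $f=[P:Q]$, where $P,Q$ are homogeneous polynomials of degree $d\geq1$ on $\C^2$ with no common zero except the origin. Let $A$ be the area of $\mathcal N$. The map $\phi(x):=f(x/|x|)$ has energy $2AdR$ in $B_R$, and by scaling it minimizes in every $B_R$. We assume $d\geq2$ and derive a contradiction.

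\setcounter{step}{0}
\begin{step}[The competitor]
For $\xi,\eta\in\Ss^2$, with representatives $\hat\xi,\hat\eta\in\C^2$, define
\[
F(\eta,\xi):=\big[\hat\eta\cdot\nabla P(\hat\xi):\hat\eta\cdot\nabla Q(\hat\xi)\big],
\]
where $\hat\eta\cdot\nabla=\hat\eta_1\partial_1+\hat\eta_2\partial_2$. This map is holomorphic outside the set $Z$ where both entries vanish. By Euler's identity, $Z$ misses the diagonal and $F(\xi,\xi)=f(\xi)$.

If $\det(\nabla P,\nabla Q)(\hat\xi)\neq0$, which holds for all but finitely many $\xi$, then $F(\cdot,\xi)$ is a M\"obius transformation. For each of the remaining $\xi$ there is just one $\eta$ with $(\eta,\xi)\in Z$, since $\nabla P$ and $\nabla Q$ do not vanish together. Thus $Z$ is finite.

Given $a\in\Ss^2$ and $x\neq0,a$, we write
\[
r=|x|,\quad\xi=\frac x{r},\quad r'=|x-a|,\quad\eta=\frac{x-a}{r'},\qquad u_a(x):=F(\eta,\xi).
\]
Any off-diagonal limit of such pairs $(\eta,\xi)$ satisfies $a\in\operatorname{span}\{\eta,\xi\}$. So for $a$ outside finitely many great circles, the closure of the set of these pairs misses $Z$. We consider only such $a$. Then $u_a$ is smooth away from $0$ and $a$, and $|Du_a|\leq C(1/r+1/r')$.

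For $r>1$, the degree of $u_a|_{\partial B_r}$ is $d$, as we see by letting $r\to\infty$. For $r<1$ it is $d-1$. Indeed, as $r\to0$ the map tends to $F(-a,\cdot)$, which is given by two polynomials of degree $d-1$ with no common zero on $\mathbb{CP}^1$.

Finally, fix a smooth $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For large $R$, let $u_{a,R}:=F(\eta_R,\xi)$, where $\eta_R$ is the direction of $x-\zeta(r/R)a$. Then $u_{a,R}=u_a$ in $B_R$ and $u_{a,R}=\phi$ outside $B_{2R}$.
\end{step}

\begin{step}[Its energy]
For a map $v$ into an oriented surface, let $\Jac v(x)$ be the signed Jacobian at $x$ of $v|_{\partial B_{|x|}}$, and put $\cQ(v):=|Dv|^2-2\Jac v$. Let $(e_1,e_2,\xi)$ be a positive orthonormal frame. In a holomorphic chart of the target, with metric $\lambda^2|dv|^2$,
\[
\cQ(v)=\lambda^2\big(|\partial_rv|^2+|\partial_{e_1}v+i\partial_{e_2}v|^2\big).
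\]
Both derivatives on the right annihilate holomorphic functions of $\xi$. Let $J(\eta,\xi)\geq0$ be the Jacobian of $F(\cdot,\xi)\colon\Ss^2\to\mathcal N$ at $\eta$, and view $\eta$ as a map into the round sphere. The chain rule gives
\[
\cQ(u_a)=J(\eta,\xi)\,\cQ(\eta)=J(\eta,\xi)\,\frac{2(1-\eta\cdot\xi)}{r'^2},
\]
because $|D\eta|^2=2/r'^2$ and $\Jac\eta=\eta\cdot\xi/r'^2$.

In $B_{2R}\setminus B_R$ we have $|\eta_R-\xi|=O(R^{-1})$ and $|D(\eta_R-\xi)|=O(R^{-2})$, so that $\cQ(u_{a,R})=O(R^{-4})$. Moreover, the integral of $\Jac u_{a,R}$ over $\partial B_r$ is $A$ times the degree. Therefore
\[
\int_{B_{2R}}|Du_{a,R}|^2\leq2A(2Rd-1)+2I(a)+O(R^{-1}),\qquad I(a):=\int_{\R^3}J(\eta,\xi)\frac{1-\eta\cdot\xi}{r'^2}\,dx .
\]
Comparing with $\phi$ and letting $R\to\infty$, we find
\begin{equation}\label{eq:I}
I(a)\geq A\qquad\text{for a.e. }a\in\Ss^2 .
\end{equation}
\end{step}

\begin{step}[Averaging in $a$]
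The same formula defines $I$ as a $1$-homogeneous function on $\R^3$, so $\int_{B_1}I=\pi\fint_{\Ss^2}I$. Let $\vartheta$ be the angle between $\eta$ and $\xi$. Changing variables from $(x,a)$ to $(x,x-a)=(r\xi,r'\eta)$, we get
\[
\int_{B_1}I=\iint_{\Ss^2\times\Ss^2}J(\eta,\xi)(1-\cos\vartheta)\bigg(\iint_{\{r,r'>0,\ |r\xi-r'\eta|<1\}}r^2\,dr\,dr'\bigg)d\eta\,d\xi .
\]
In the inner integral, $a=r\xi-r'\eta$ ranges over a planar sector of opening $\pi-\vartheta$, with area element $\sin\vartheta\,dr\,dr'$. If $\alpha$ is the angle from $-\eta$ to $a$, then $r=|a|\sin\alpha/\sin\vartheta$. Hence the inner integral equals $\frac14\sin^{-3}\vartheta\int_0^{\pi-\vartheta}\sin^2\alpha\,d\alpha$. In terms of $q=q(\eta,\xi):=\cot(\vartheta/2)$, this gives
\begin{equation}\label{eq:avg}
\fint_{\Ss^2}I=\fint_{\Ss^2}\int_{\Ss^2}J(\eta,\xi)H(q)\,d\eta\,d\xi,\qquad H(q):=\frac{(1+q^2)^2\arctan q+q^3-q}{4q^3}.
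\end{equation}

We need two properties of $H$. First, for every fixed $\eta$,
\begin{equation}\label{eq:one}
\fint_{\Ss^2}H(q(\eta,\xi))\,d\xi=\int_0^\infty\frac{2qH(q)}{(1+q^2)^2}\,dq=-\frac12\bigg[\frac{\arctan q}q+\frac1{1+q^2}\bigg]_0^\infty=1 .
\end{equation}
Second, $H$ extends to a smooth even function on $\R$, and for $q>0$
\[
H''(q)=\frac{q^2+3}{q^5}\Big(\arctan q-\frac{3q}{q^2+3}\Big)>0 .
\]
Indeed, the bracket vanishes at $0$ and has derivative $4q^4(1+q^2)^{-1}(3+q^2)^{-2}$. Thus $z\mapsto H(|z|)$ is strictly convex on $\C$.
\end{step}

\begin{step}[Conclusion]
For $y=[y_1:y_2]\in\mathcal N$, let $T_y(\xi)$ be the solution $\eta$ of $F(\eta,\xi)=y$. By the area formula, \eqref{eq:avg} becomes
\[
\fint_{\Ss^2}I=\int_{\mathcal N}\fint_{\Ss^2}H\big(q(T_y(\xi),\xi)\big)\,d\xi\,dA(y).
\]
For all but finitely many $y$, the fiber $f^{-1}(y)$ consists of $d$ distinct points $\eta_1,\dots,\eta_d$. These are the zeros of $P_y:=y_2P-y_1Q$.

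Fix $\xi$ outside this fiber. After a unitary change of coordinates, $\hat\xi=(1,0)$. The coordinate $z=\hat\eta_1/\hat\eta_2$ is then the stereographic projection from $\xi$, so $|z|=q(\eta,\xi)$. If $z_i$ is the coordinate of $\eta_i$, then $P_y(X_1,X_2)=c\prod_i(X_1-z_iX_2)$ and $\nabla P_y(1,0)=c\,(d,-\sum_iz_i)$. Hence $T_y(\xi)$ has coordinate $\frac1d\sum_iz_i$. Since $d\geq2$, strict convexity gives
\[
H\big(q(T_y(\xi),\xi)\big)<\frac1d\sum_{i=1}^dH(q(\eta_i,\xi)).
\]
Averaging in $\xi$ and using \eqref{eq:one}, we obtain $\fint_{\Ss^2}I<A$. This contradicts \eqref{eq:I}, so $d=1$ and Theorem \ref{thm:deg} is proved.\qed
\end{step}

\section{The Dini threshold in three dimensions}\label{sec:3d}

In this section $n=m=3$, and $A$ is the area of $\partial K$. Let $\cT$ be the set of non-constant $0$-homogeneous maps $\phi\colon\R^3\to\overline M$ that minimize in every ball.

For $\phi\in\cT$, the function $\rho\circ\phi$ is continuous and homogeneous, hence constant. The constant is zero, since otherwise $\phi$ would be harmonic and so constant. Thus $\phi$ is a minimizing harmonic map into $\partial K$, smooth away from the origin by \ref{eps}. By Theorem \ref{thm:deg},
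\begin{equation}\label{eq:T}
\phi|_{\Ss^2}\colon\Ss^2\to\partial K\ \text{ is a diffeomorphism},\qquad E(\phi,0,r)\equiv2A .
\end{equation}
By \ref{mon}--\ref{eps}, it follows that $\cT$ is compact in $C^1_\loc(\R^3\setminus\{0\})$, and that $E(u,x,0^+)=2A$ at every discontinuity of every minimizer $u$.

\subsection{Proof of Theorem \ref{thm:3d}(i)}

Let $\mathcal I:=\sup_p\int_0^1r_p(t)\,dt/t<\infty$. Suppose that $K$ is not $3$-regular. By \ref{eps}, there are minimizers $u_i$ bounded in $W^{1,2}(B_2)$, points $y_i\in B_{3/2}$ with $u_i(y_i)\in M$, and radii $\delta_i\to0$ such that $E(u_i,y_i,\delta_i)>\e_0^2$.

\setcounter{step}{0}
\begin{step}[Blow-up]
Divide $[\delta_i,\sqrt{\delta_i}]$ into $k_i$ intervals of equal logarithmic length, where $k_i\to\infty$ and $k_i=o(|\log\delta_i|)$. On one of them the bounded monotone function $E(u_i,y_i,\cdot)$ increases by $O(1/k_i)$. Let $\lambda_i$ be the geometric midpoint of this interval. By \ref{mon}--\ref{dist}, the maps $v_i:=u_i(y_i+\lambda_i\,\cdot)$ subconverge in $C^1_\loc(\R^3\setminus\{0\})$ to some $\phi\in\cT$. Set $w_i:=\rho\circ v_i$ and $F_i:=\Pi\circ v_i$. Since $w_i(0)>0$ and $w_i$ is subharmonic, $w_i$ is positive somewhere on $\partial B_1$.
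\end{step}

\begin{step}[Preimages of caps are thin]
We claim that there is $C_1=C_1(\phi)$ with the following property. Let $L>1$ and let $i$ be large, depending on $L$. If $|\log|x||\leq L-1$, $\tau\leq R_0/2$ and $C_1r_p(\tau)\leq\frac12$, then
\begin{equation}\label{eq:thin3}
|B_\sigma(x)\cap F_i^{-1}(C_p(\tau))|<\tfrac12|B_\sigma|\qquad\text{for }\sigma=C_1r_p(\tau)|x| .
\end{equation}

Indeed, by \eqref{eq:T} and the $C^1$ convergence, the maps $\xi\mapsto F_i(s\xi)$ with $|\log s|\leq L$ are diffeomorphisms from $\Ss^2$ to $\partial K$, with bi-Lipschitz constants depending only on $\phi$. Suppose that the inequality in \eqref{eq:thin3} fails for some $\sigma=\hat\sigma|x|$ with $\hat\sigma\leq\frac12$. By Fubini's theorem, some sphere $\partial B_s$ meets the set on the left in area at least $\sigma^2$.

Map this intersection by $F_i$ and project it to $S_p(\tau)$. By Lemma \ref{lem:caps}(d), the image has area at least $c\hat\sigma^2$ and diameter at most $C\hat\sigma$. Its convex hull lies in $S_p(\tau)$. The area of a planar convex set is at most $\pi$ times the product of its inradius and its diameter. Hence $r_p(\tau)\geq c'\hat\sigma$, and the claim follows with $C_1>1/c'$.
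\end{step}

\begin{step}[The chain]
Fix $L:=6C_1\mathcal I+1$ and a small $\eta>0$. For large $i$ we have $w_i\leq\eta$ in $\{|\log|x||\leq L\}$. Choose $x_0\in\partial B_1$ with $t_0:=w_i(x_0)>0$, and let $t_j:=2^jt_0$. We construct points $x_j$ with $|\log|x_j||\leq L-1$ such that, with $p_j:=F_i(x_j)$,
\[
w_i(x_j)=t_j,\qquad p_{j+1}\in C_{p_j}(2t_j).
\]

Suppose that $x_0,\dots,x_j$ have been found, so that $t_j\leq\eta$. Summing the bounds from Lemma \ref{lem:caps}(b), we get $|\nu(p_j)-\nu(p_0)|\leq C\sqrt{t_j}$. By Lemma \ref{lem:caps}(c),
\[
C_{p_j}(2t_j)\subset C_{p_0}(\tau_j),\qquad\tau_j:=C_2\sqrt{t_j},
\]
where $C_2$ depends only on $K$. Since $r_p(\tau)|\log\tau|\leq\mathcal I$ for $\tau<1$, we can choose $\eta$ independently of $i$ so that $\tau_j\leq\min\{R_0,1\}/2$ and $C_1r_{p_0}(\tau_j)\leq\frac12$. Then \eqref{eq:thin3} and Lemma \ref{lem:grow} give $x_{j+1}$ with $|x_{j+1}-x_j|\leq C_1r_{p_0}(\tau_j)|x_j|$. The $\tau_l$ form a geometric sequence with ratio $\sqrt2$, so
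\[
\big|\log|x_{j+1}|\big|\leq2C_1\sum_{l\leq j}r_{p_0}(\tau_l)\leq\frac{2C_1\mathcal I}{\log\sqrt2}\leq L-1 .
\]
The construction therefore never stops. This is absurd, since $t_j\to\infty$ while $t_j\leq\eta$.\qed
\end{step}

\subsection{Proof of Theorem \ref{thm:3d}(ii)}

It suffices to treat $n=3$, since a minimizer remains one when dummy variables are added. The first step follows the idea of Hardt and Lin's stability theorem for singularities \cite{HL}.

\setcounter{step}{0}
\begin{step}[A minimizer close to a cone at all scales]
By \ref{bdry} and degree theory, a minimizer whose boundary values are a diffeomorphism $\partial B_1\to\partial K$ has a discontinuity. Blowing up there gives some $\phi\in\cT$. Let $u_\e$ be a minimizer in $B_1$ with boundary values $\phi+\e\nu(\phi)$. Comparison with the homogeneous extension of these data shows that $\limsup_{\e\to0}E(u_\e,0,1)\leq2A$.

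Let $u_0$ be a weak limit of $u_\e$, extended by $\phi$ outside $B_1$. Its energy in $B_1$ is at most that of $\phi$, so it minimizes in every ball. For topological reasons it has a discontinuity $\bar x$, and
\[
E(u_0,\bar x,0^+)=2A=\lim_{r\to\infty}E(u_0,\bar x,r).
\]
Thus $u_0$ is homogeneous about $\bar x$. As it equals $\phi$ outside $B_1$, \eqref{eq:T} gives $\bar x=0$ and $u_0=\phi$. By \ref{cpt}, \ref{eps} and \ref{bdry}, we conclude that $u_\e\to\phi$ in $W^{1,2}_\loc(B_1)$ and in $C^1(\overline{B_1}\setminus B_r)$ for every $r>0$.

Each $u_\e$ has a discontinuity $x_\e$, and $x_\e\to0$. For $r\leq\frac12$ we have
\[
2A\leq E(u_\e,x_\e,r)\leq E(u_\e,x_\e,\tfrac12)\to2A .
\]
So for any choice of $r_\e\in(0,\frac18]$, the maps $u_\e(x_\e+r_\e\,\cdot)$ subconverge in $C^1(\overline{B_2}\setminus B_{1/2})$ to an element of $\cT$.

We now fix a small $\e$ and translate $x_\e$ to the origin. Call the resulting map $u$ and its domain $\Omega$, and let $F:=\Pi\circ u$. By \eqref{eq:T} and the compactness of $\cT$, we have $F\in C^1(\overline\Omega\setminus\{0\})$ and, for some $L>1$,
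\begin{equation}\label{eq:subm}
|DF(x)|\leq\frac L{|x|},\qquad|DF(x)\xi|\geq\frac{|\xi|}{L|x|}\quad\text{for }\xi\perp x .
\end{equation}
\end{step}

\begin{step}[The fibers]
By \eqref{eq:subm}, the kernel of $DF$ is spanned by a continuous field $X$ with $X\cdot x=|x|$ and $|X|\leq1+L^2$. Near $\partial\Omega$ this field is close to the outer normal, because $u_\e$ is $C^1$-close to $\phi$ there.

Let $p\in\partial K$. Since $F(\partial\Omega)=\partial K$, there is an integral curve $\Gamma_p\colon(0,R_p]\to\overline\Omega$ of $X$ with
\[
F(\Gamma_p(s))=p,\qquad|\Gamma_p(s)|=s,\qquad\Gamma_p(R_p)\in\partial\Omega .
\]
The function $v:=\ell_p(u)$ equals $\e$ at $\Gamma_p(R_p)$. By transversality and uniform continuity near $\partial\Omega$, there are $\sigma>0$, independent of $p$, and a point $x_0$ on $\Gamma_p$ with two properties. First, $v\geq\e/2$ in $B_\sigma(x_0)$. Second, the arc of $\Gamma_p$ from $x_0$ to the origin stays at distance at least $3\sigma$ from $\partial\Omega$.
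\end{step}

\begin{step}[Propagation]
Let $t_0:=\frac12\min\{\e,R_0\}$ and $\tau_j:=\theta^{j+1}t_0$, with $\theta$ as in Lemma \ref{lem:chain}. Define
\[
\sigma_j:=c\,|x_j|\,s_p(\tau_j),\qquad x_{j+1}:=\Gamma_p\Big(|x_j|-\frac{\sigma_j}{1+L^2}\Big).
\]
We take $c>0$ small, independently of $p$, so that $\sigma_j\leq\min\{\sigma,|x_j|/6\}$. The $\sigma_j$ are non-increasing and $|x_{j+1}-x_j|\leq\sigma_j$.

By \eqref{eq:subm}, $|F-p|\leq6Lc\,s_p(\tau_j)$ in $B_{3\sigma_j}(x_j)$. For small $c$, Lemma \ref{lem:caps}(d),(e) show that $F\in C_p(\tau_j)$ and $\nu(u)\cdot\nu(p)>0$ in this ball. Hence, using \ref{EL},
\[
v=\ell_p(F)+w\,\nu(u)\cdot\nu(p)\geq-\tau_j,\qquad\Delta v=-\mu\,\nu(u)\cdot\nu(p)\leq0\qquad\text{in }B_{3\sigma_j}(x_j).
\]
Lemma \ref{lem:chain} gives $w(x_j)\geq v(x_j)>0$ for all $j$. On the other hand,
\[
\inf_j|x_j|\leq2\exp\Big(-\frac c{1+L^2}\sum_js_p(\tau_j)\Big)\leq C\exp\Big(-c'\int_0^1s_p(t)\,\frac{dt}t\Big),
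\]
with $C$ and $c'>0$ independent of $p$. By hypothesis, the right-hand side can be made arbitrarily small by the choice of $p$. So the discontinuity at the origin lies in the closure of $\{w>0\}$. Since $w(0)=0$ by \ref{dist}, it lies on the free boundary.\qed
\end{step}

\section{Discontinuities on free boundaries in high dimensions}\label{sec:high}

We now prove Theorem \ref{thm:high}. We use the equivariant ansatz of Smith's harmonic suspensions \cite{Sm}, which forces high-order branching along an axis. Minimality will follow from Hardy's inequality, as in \cite{JK} and \cite[Proposition 3.1]{FGKS2}. To apply that inequality we prove a gradient bound of Cheng's type \cite{Ch} with explicit dependence on the dimension.

Fix an integer $k\geq1/\gamma$, and let $\psi^{-1}(t):=\sup\{s\geq0:\psi(s)\leq t\}$ for small $t$. By Fubini's theorem, the hypothesis gives
\begin{equation}\label{eq:div}
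\int_0\psi^{-1}(t)^{1/k}\,\frac{dt}t=\infty .
\end{equation}
Let $n\geq4$. A suitably normalized orthogonal basis of the spherical harmonics of degree $k$ defines a non-constant map $\Phi\colon\Ss^{n-2}\to\Ss^{m-2}$ with
\[
-\Delta_{\Ss^{n-2}}\Phi=\lambda\Phi,\qquad|D\Phi|^2=\lambda,\qquad\lambda:=k(k+n-3)\leq2k^2n .
\]
This fixes $m$. We write $x=(x',z)\in\R^{n-1}\times\R$ and $r=|x'|$, and we look for a map
\begin{equation}\label{eq:ansatz}
u=\big(a\,\Phi(x'/r),\,b\big),\qquad U=(a,b)=U(r,z).
\end{equation}
Fix $T$ with $K_2\subset B_{T/8}$. We write $\nu=(\nu_a,\nu_b)$ and $\kappa$ for the normal and the curvature of $\partial K_2$, and $(0,\pm b_0)$ for its poles. The radius $R_0$ of $K_2$ also works for $K_m$. We will use repeatedly that the axis $\{r=0\}$ has zero capacity.

\setcounter{step}{0}
\begin{step}[The reduced problem]
Minimize
\[
\int_{B_1}\Big(|DU|^2+\frac\lambda{r^2}a^2\Big)dx
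\]
among maps $U(r,z)$ into $\R^2\setminus\operatorname{int}K_2$, with $a$ even and $b$ odd in $z$, and with $U=T(r,z)$ on $\partial B_1$. The map $T(r,z)/|x|$ has finite energy, so a minimizer exists. Replacing $U$ by $(|a|,|b|\sgn z)$ and truncating radially, we may assume that $U$ takes values in
\[
Y:=\{a\geq0\}\cap\overline{B_T}\setminus\operatorname{int}K_2,\qquad\text{and that }zb\geq0 .
\]

On $Y$ we use the coordinates $(\vartheta,w)$, where $w$ is the distance to $K_2$ and $\vartheta$ is the arclength of the nearest point, measured from the positive $a$-axis. Then $|DU|^2=(1+\kappa w)^2|D\vartheta|^2+|Dw|^2$, and the constraint is $w\geq0$.

Away from the axis this is a two-dimensional problem. Consider small discs $D_s$ in the $(r,z)$-plane that are centered on $\{z=0\}$ or disjoint from it. Replacing $(\vartheta,w)$ by its harmonic extension in $D_s$, and symmetrically in the mirror disc, gives
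\[
\int_{D_s}|D(\vartheta,w)|^2\leq Cs\int_{\partial D_s}|D(\vartheta,w)|^2+Cs^2 .
\]
By Morrey's lemma, $U$ is continuous in $B_1\cap\{r>0\}$.

We now take first variations in this region. They are valid for all test functions, by averaging over the symmetries. Varying $w$ gives
\[
\Delta w\leq G:=\kappa(1+\kappa w)|D\vartheta|^2+\lambda r^{-2}a\nu_a,
\]
with equality in $\{w>0\}$. Since $G\geq0$ and $w\geq0$, the function $w$ is subharmonic, so $0\leq\Delta w\leq G$. Together with the equation for the unconstrained variable $\vartheta$, this yields $|\Delta U|\leq C(1+|DU|^2)$ locally. Continuous weak solutions of such an inequality belong to $W^{2,q}_\loc$ for all $q<\infty$ (see \cite[Chapter VI]{G}). Hence $Dw=0$ and $D^2w=0$ a.e.\ on $\{w=0\}$. Writing $\se:=|DU|^2$, we arrive at
\begin{equation}\label{eq:U}
-\Delta U+\frac\lambda{r^2}(a,0)=\mu\,\nu(U),\qquad\mu=\Big(\kappa\se+\frac\lambda{r^2}a\nu_a\Big)\chi_{\{w=0\}} .
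\end{equation}
\end{step}

In the next two steps, $c$ and $C$ depend only on $K_2$ and $T$, while $C_k$ may also depend on $k$. None of them depends on $n$.

\begin{step}[Two differential inequalities]
Let $U^h$ be the translate of $U$ by $h$ in a coordinate direction, and let $\delta U:=(U^h-U)/h$. Where $w=0$, Taylor's formula for the signed distance to $\partial K_2$ gives
\[
\nu\cdot(U^h-U)\geq-\tfrac12\kappa|U^h-U|^2-O(|h|^3).
\]
The same holds with $U$ and $U^h$ exchanged. Therefore, locally,
\[
-\delta U\cdot\delta(\mu\nu)\geq-\tfrac12\big(\mu\kappa+(\mu\kappa)^h\big)|\delta U|^2-O(|h|).
\]
Insert this and \eqref{eq:U} into $\frac12\Delta|\delta U|^2=|D\delta U|^2+\delta U\cdot\delta\Delta U$, let $h\to0$, and sum over the directions. In the sense of distributions,
\[
\tfrac12\Delta\se\geq|D^2U|^2-\mu\kappa\se+\lambda Da\cdot D(r^{-2}a).
\]
The last term is at least $-\lambda r^{-4}a^2$. Almost everywhere on $\{w=0\}$ we have $\nu\cdot D_{ij}U=-\kappa D_i\vartheta D_j\vartheta$, so $|D^2U|^2\geq\kappa^2\se^2$ there. This cancels the term of $\mu\kappa\se$ that is quadratic in $\se$, and we obtain
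\begin{equation}\label{eq:boch}
\Delta\se\geq-C\lambda(r^{-2}\se+r^{-4}).
\end{equation}

Next, on $Y$ we have $\Hess\vartheta\geq-C(d\vartheta^2+dw^2)$ and $\Hess(w^2)\geq2\,dw^2$. Choosing first $N_1$ and then $N_2$ large, the function $\Psi:=e^{N_1\vartheta}+N_2w^2$ satisfies $\Hess\Psi\geq c\,\mathrm{Id}$ on $Y$. Also $\nabla\Psi\cdot\nu=0$ where $w=0$. So \eqref{eq:U} gives
\begin{equation}\label{eq:cvx}
\Delta(\Psi\circ U)\geq c\se-C\lambda r^{-2}.
\end{equation}
\end{step}

\begin{step}[The gradient bound]
Let $x_0\in B_{1/2}$ with $R:=r(x_0)/2>0$. Then $B_R(x_0)\subset B_1$, and $r\geq R$ in this ball. By \eqref{eq:boch} and \eqref{eq:cvx}, for a suitable constant $C'$,
\[
\Delta\big(\se+C'\lambda R^{-2}\,\Psi\circ U\big)\geq-C\lambda^2R^{-4}\qquad\text{in }B_R(x_0).
\]
Since $\Psi$ is bounded on $Y$, the mean value inequality gives, for $s\leq R$,
\[
\se(x_0)\leq\fint_{B_s(x_0)}\se+C\Big(\lambda+\frac{\lambda^2}n\Big)R^{-2}\leq\fint_{B_s(x_0)}\se+C_knR^{-2}.
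\]
Using \eqref{eq:cvx} again,
\[
C\geq\fint_{\partial B_R(x_0)}\Psi\circ U-\Psi(U(x_0))=\int_0^R\frac sn\fint_{B_s(x_0)}\Delta(\Psi\circ U)\,ds\geq\frac{R^2}{2n}\big(c\se(x_0)-C_knR^{-2}\big).
\]
Thus $\se\leq C_kn/r^2$ in $B_{1/2}$, and so
\begin{equation}\label{eq:mu}
0\leq\mu\leq C_k\frac n{r^2}\qquad\text{in }B_{1/2}.
\end{equation}
\end{step}

\begin{step}[Minimality]
The map $u$ in \eqref{eq:ansatz} is in $W^{1,2}$ and avoids the interior of $K_m$. By \eqref{eq:U}, it solves $-\Delta u=\mu\,\nu(u)$ off the axis. Recall Hardy's inequality
\[
\frac{(n-3)^2}4\int\frac{|\zeta|^2}{r^2}\leq\int|D\zeta|^2,\qquad\zeta\in W^{1,2}_0(B_{1/2};\R^m).
\]
By this inequality, \eqref{eq:mu} and density, the equation may be tested with any such $\zeta$.

Let $u+\zeta$ be a competitor. Where $\mu\neq0$, it avoids the ball $B_{R_0}(u-R_0\nu(u))$, so $2\nu(u)\cdot\zeta\geq-|\zeta|^2/R_0$. Hence, integrating over $B_{1/2}$,
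\[
\int|D(u+\zeta)|^2-\int|Du|^2=\int\big(|D\zeta|^2+2\mu\,\nu(u)\cdot\zeta\big)\geq\Big(\frac{(n-3)^2}4-\frac{C_kn}{R_0}\Big)\int\frac{|\zeta|^2}{r^2}.
\]
For large $n$ this is non-negative, so $u$ is a minimizing constraint map in $B_{1/2}$.
\end{step}

\begin{step}[Behavior along the axis]
In the upper half ball we have $-\Delta b=\mu\nu_b\geq0$, and $b=Tz$ on its boundary. Thus $b\geq Tz$ there. In particular $b\geq T/5>b_0$ near $x_0:=(0,\frac14)$, so $u$ is harmonic near $x_0$.

At a continuity point of $u$ on the axis we have $a=0$, because $\Phi$ is not constant. As $b$ is odd, continuity at the origin would give $u(0)=0$, which is impossible. Let $z_*\in[0,\frac14)$ be the largest height with $(0,z_*)\in\Sigma(u)$. Fix $z_1\in(z_*,\frac14)$ and let $\Gamma:=\{0\}\times[z_1,\frac14]$. We will show that $w(0,z_1)>0$.

Near $\Gamma$ the map $u$ is Lipschitz. Since $0\leq\nu_a\leq Ca$ on $\partial K_2\cap Y$, both $\mu$ and $V:=\mu\nu_a/a$ are bounded near $\Gamma$ (we set $V=0$ where $a=0$). Regard $\tilde a:=a/r^k$ as a function on $\R^{n-1+2k}\times\R$, radial in the first variable. It lies in $W^{1,2}$ near $\Gamma$, because $U$ has finite energy. The first component of \eqref{eq:U} becomes $-\Delta\tilde a=V\tilde a$. This holds weakly across the axis, so $\tilde a$ is bounded near $\Gamma$. In other words, $a\leq Cr^k$ near $\Gamma$.

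Consequently, near $\Gamma$ the function $v:=b-b_0$ is continuous and superharmonic, and it satisfies $v\geq-\psi(Cr^k)$. It is positive near $x_0$. Choose $t_0$ and $c$ small, and set
\[
\sigma_j:=c\,\psi^{-1}(\theta^{j+1}t_0)^{1/k}.
\]
Then $v\geq t_0$ in $B_{\sigma_0}(x_0)$, and $v\geq-\theta^{j+1}t_0$ in $B_{3\sigma_j}(x)$ for every $x\in\Gamma$. By \eqref{eq:div} we have $\sum_j\sigma_j=\infty$. So finitely many steps along $\Gamma$, the $j$-th of length at most $\sigma_j$, lead from $x_0$ to $(0,z_1)$. Lemma \ref{lem:chain} gives $w\geq v>0$ at this point.

Letting $z_1\to z_*$, we conclude that the discontinuity $(0,z_*)$ lies on the free boundary. This proves Theorem \ref{thm:high}.\qed
\end{step}

\section{Bodies of revolution}\label{sec:rev}

Let $K\subset\R^3$ and $t\leq R_0/2$. The cap $C_p(t)$ is the graph over $S_p(t)$ of a convex depth function with values in $[0,t]$. The Laplacian of this function is at least the sum of the principal curvatures. If that sum is at least $h>0$ on $C_p(t)$, averaging over a circle gives
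\begin{equation}\label{eq:mean}
r_p(t)\leq2\sqrt{t/h}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:rev}]
(i) At a pole $p_0$ we have $s_{p_0}(t)=\psi^{-1}(t)$ for small $t$. By Fubini's theorem, $\int_0\psi^{-1}(t)\,dt/t$ and $\int_0\log(1/\psi)\,ds$ converge or diverge together. If they diverge at one pole, Theorem \ref{thm:3d}(ii) applies.

Suppose that they converge at both poles. Given $p\in\partial K$, let $\sigma$ be the length of the component of $\nu(p)$ orthogonal to the axis. Choose a pole $p_0$ with $|\nu(p)-\nu(p_0)|\leq2\sigma$.

For small $t\geq R_0\sigma^2/8$, Lemma \ref{lem:caps}(c) gives $C_p(t)\subset C_{p_0}(C\sqrt t)$, so that
\[
r_p(t)\leq2\psi^{-1}(C\sqrt t)+C\sqrt t .
\]
For $t\leq R_0\sigma^2/8$, Lemma \ref{lem:caps}(b) shows that the component of $\nu$ orthogonal to the axis has length at least $\sigma/2$ on $C_p(t)$. The principal curvature along the parallels is this length divided by the distance to the axis, so it is at least $c\sigma$. By \eqref{eq:mean}, $r_p(t)\leq C\sqrt{t/\sigma}$.

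These two bounds control $\int_0^1r_p(t)\,dt/t$ uniformly in $p$, and Theorem \ref{thm:3d}(i) applies.

(ii) Since $\psi''$ is non-decreasing, both $\psi''(s)$ and $\psi'(s)/s$ are at least $\psi(s)$ for small $s>0$. So, for small $s$, all principal curvatures of $\partial K_m$ at distance at least $s$ from the axis are at least $c\psi(s)$.

Let $t$ be small and $d:=\diam S_p(t)$, which is then small by strict convexity. The set $S_p(t)$ contains a segment of length $d/2$ that starts at $p$. The points of this segment that lie over the $(d/32)$-neighborhood of the axis have total length at most $d/8$. Hence the depth function has second derivative at least $c\psi(d/32)$ on a subset of length $d/8$ of the first half of the segment. Integrating twice,
\begin{equation}\label{eq:width}
t\geq c\,d^2\,\psi(d/32).
\end{equation}
If $\psi(s)\geq\exp(-s^{-\e})$ for small $s$, then \eqref{eq:width} gives $\omega(t)=O(|\log t|^{-1/\e})$. When this holds for every $\e>0$, Theorem \ref{thm:all} applies.

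Otherwise there are $\gamma>0$ and $s_i\to0$ with $\log(1/\psi(s_i))\geq s_i^{-\gamma}$. Since $\psi$ is increasing, $\int_0^{s_i}s^{\gamma-1}\log(1/\psi)\,ds\geq1/\gamma$ for all $i$. The integral therefore diverges, and Theorem \ref{thm:high} applies.
\end{proof}

\end{document}
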